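\documentclass[11pt]{scrartcl}
\usepackage{fullpage}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{claim}{Claim}

\newcommand{\kriz}{K\v{r}\'{i}\v{z}}
\newcommand{\pal}{P\'alv\"olgyi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{All subtransitive sets are subsoluble}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A finite Euclidean set is \emph{subsoluble} if it embeds in a finite set on which a soluble group of isometries acts transitively. Behague showed that nearly all the Ramsey sets known in 2025 are subsoluble, and asked whether every transitive set is. We prove that the answer is yes. In fact, for any prime $p$, every subset of a finite transitive set embeds in an orbit of a finite $p$-group whose radius is arbitrarily close to the circumradius of the subset. This also solves a problem of \pal. We then characterise the subsoluble sets by an algebraic condition, which holds for every spherical set with rational squared distances.
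\end{abstract}

\section{Introduction}

We call a finite set $X\subset\R^d$ \emph{Ramsey} if, for each number of colours, all colourings of a Euclidean space of large enough dimension contain a monochromatic copy of $X$. Throughout, copies are isometric. Erd\H{o}s et al.~\cite{egmrss} proved that a Ramsey set must lie on a sphere. For a spherical set $X$ we write $\rho(X)$ for its \emph{circumradius}, the radius of the sphere through $X$ centred in the affine hull of $X$. For many years the main source of Ramsey sets was symmetry.

\begin{definition}
A finite Euclidean set is \emph{transitive} if some group of isometries acts transitively on it, and \emph{soluble} if the group can be taken to be soluble. A set is \emph{subtransitive} (respectively \emph{subsoluble}) if it has a copy inside a transitive (respectively soluble) set, in any dimension.
\end{definition}

\kriz~\cite{kriz} proved that subsoluble sets are Ramsey. Leader, Russell and Walters~\cite{lrw} conjectured that the Ramsey sets are exactly the subtransitive ones, and reduced one direction to their Block Sets Conjecture. Karamanlis~\cite{karamanlis} showed that simplices are subsoluble, and Behague then found many further examples.

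\begin{theorem}[\cite{behague}]\label{thm:behague}
Isosceles trapezia are subsoluble, as are the regular polytopes other than perhaps the $120$-cell and the $600$-cell, and the set of permutations of any vector of the form $(\alpha,\ldots,\alpha,\beta,\ldots,\beta,\gamma,\delta)$.
\end{theorem}

Behague asked about the two missing polytopes, about permutations of arbitrary vectors, about transitive sets on which a soluble group has two orbits, and finally whether every transitive set is subsoluble. Ivan, Leader and Walters~\cite{ilw} have since shown that certain generalised prisms are subsoluble.

The Ramsey sets themselves are now understood. \pal~\cite{heptagon} gave a spherical set that is not Ramsey, and announced a proof, found by ChatGPT, that transitive sets are Ramsey. A preprint of OpenAI~\cite{openai} classifies the Ramsey sets by a tensor condition. It shows that they include all subtransitive sets, and also some kites which are not subtransitive~\cite{kites}. So not every Ramsey set is subsoluble. However, the classification rests on the Hales--Jewett theorem and ultrafilters, and does not tell us which sets \emph{are} subsoluble. Our main theorem answers this.

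\begin{theorem}\label{thm:main}
Let $X$ be a non-empty finite Euclidean set and let $p$ be a prime. The following are equivalent.
\begin{enumerate}[(i)]
\item $X$ is subsoluble.
\item $X$ is subtransitive.
\item $X$ is spherical and, for every $\eps>0$, there are a finite $p$-group $P\le O(n)$ and a vector $v\in\R^n$ with $|v|<\rho(X)+\eps$ such that $Pv$ contains a copy of $X$.
\item $X$ has a copy in some $\R^n$ on which the tensor $\sum_{i=1}^n x_i\otimes x_i\in\R\otimes_\Q\R$ is constant.
\end{enumerate}
\end{theorem}

In particular, all four of the questions above have positive answers. Together with \kriz's theorem, this gives a short new proof that transitive sets are Ramsey; only Section~\ref{sec:transitive} is needed for that.

Condition (iv) is the equation of a sphere with products replaced by tensor products. It can be viewed as a sum-of-squares version of the condition in~\cite{openai}, and it provides many examples with no visible symmetry.

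\begin{corollary}\label{cor:rational}
Every finite spherical set whose squared distances are rational is subsoluble.
\end{corollary}

Condition (iii) solves a problem of \pal~\cite{ncs}, who asked whether every subtransitive (or subsoluble) set lies in a transitive (or soluble) set of almost the same circumradius. This was known for simplices~\cite{matousek}. A spherical set $X$ is \emph{nearcircumsphere-Ramsey} if, for all $k$ and $\eps>0$, every $k$-colouring of a sphere of radius $\rho(X)+\eps$ and large enough dimension contains a monochromatic copy of $X$. The main theorem of~\cite{ncs} states that soluble sets have this property, so (iii) immediately gives the following.

\begin{corollary}\label{cor:ncs}
Every subtransitive set is nearcircumsphere-Ramsey.
\end{corollary}

Our construction is combinatorial, and it also yields the Block Sets Conjecture, with a block size that does not depend on the number of colours (Corollary~\ref{cor:blocks}). An appendix to~\cite{ncs} reports unverified proofs by ChatGPT of that conjecture for the templates $112233$ and $12345$, and of Corollary~\ref{cor:ncs} for regular polytopes.

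Finally, we show that (iii) fails with radius exactly $\rho(X)$, and that soluble groups of bounded derived length do not suffice.

\begin{theorem}\label{thm:sharp}
\begin{enumerate}[(a)]
\item There is a subtransitive set $X$ with no copy in any transitive set of circumradius $\rho(X)$.
\item Let $\ell\ge1$ and $m\ge 2^\ell+2$, and let $\alpha_1,\ldots,\alpha_m$ be distinct reals. The set of permutations of $(\alpha_1,\ldots,\alpha_m)$ has no copy in an orbit of a finite soluble group of isometries of derived length at most $\ell$.
\end{enumerate}
\end{theorem}

Part (a) was observed by Bukh and Karasev~\cite{bukh}; we include its short proof.

\subsection{Paper Outline}

Section~\ref{sec:prelim} sets up notation. In Section~\ref{sec:transitive} we embed each transitive set in a $p$-group orbit of nearly the same radius, and in Section~\ref{sec:radius} we embed each subtransitive set in a transitive set of nearly the same radius. These two results give (ii)$\Rightarrow$(iii) in Theorem~\ref{thm:main}, while (iii)$\Rightarrow$(i)$\Rightarrow$(ii) is trivial. The equivalence of (ii) and (iv) is proved in Section~\ref{sec:tensor}. Section~\ref{sec:sharp} contains the proof of Theorem~\ref{thm:sharp}, and Section~\ref{sec:open} some open questions.

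\section{Preliminaries}\label{sec:prelim}

\subsection{Orbits and wreath products}

An \emph{orbit of radius $r$} is a set $Gv$ with $G\le O(n)$ finite and $|v|=r$. Moving its centroid to the origin turns a transitive set $X$ into an orbit of radius $\rho(X)$. Vectors whose coordinates are rearrangements of one another lie in a single orbit of the symmetric group.

Let $A$ be a finite alphabet. A permutation group $P$ on a finite set $\Omega$ acts on the words $A^\Omega$ by permuting positions. If $Q$ is a permutation group on $\Omega'$, then the wreath product $P\wr Q=P^{\Omega'}\rtimes Q$ acts on $\Omega\times\Omega'$, and it is a $p$-group if $P$ and $Q$ are. We regard a word in $A^{\Omega\times\Omega'}$ as a sequence of \emph{blocks} from $A^\Omega$, indexed by $\Omega'$. The following is immediate from the definition.

\begin{lemma}\label{lem:wreath}
Two words in $A^{\Omega\times\Omega'}$ lie in the same orbit of $P\wr Q$ if and only if, after each block is replaced by its $P$-orbit, they lie in the same orbit of $Q$.
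\end{lemma}

\subsection{Patterns}

A \emph{pattern} over $A$ in $s$ variables is a word $w\in(A\sqcup\{z_1,\ldots,z_s\})^\Omega$ containing at least one variable. Its entries from $A$ are its \emph{constants}. For $x\in A^s$, let $w(x)\in A^\Omega$ be the result of substituting $x_i$ for each $z_i$.

A \emph{$p$-pattern} is a pattern together with a $p$-group $P$ of permutations of $\Omega$. We write $[w](x)$ for the $P$-orbit of $w(x)$, and call $w$ \emph{symmetric} if $[w](x)$ is unchanged when the entries of $x$ are permuted. If $|A|\ge2$, then all variables occur equally often in a symmetric $p$-pattern: take letters $a\ne b$ and count the $a$'s in $w(x)$, where $x$ has one entry $a$ and all other entries $b$.

\section{Transitive sets are subsoluble}\label{sec:transitive}

\begin{theorem}\label{thm:transitive}
Let $X$ be transitive, let $p$ be a prime and let $\eps>0$. Then $X$ has a copy in an orbit of a $p$-group, of radius less than $\rho(X)+\eps$.
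\end{theorem}

The key is the following lemma. It says that, with the help of constants, a $p$-group can imitate the full symmetric group.

\begin{lemma}\label{lem:symmetric}
For every prime $p$, finite alphabet $A$ and $s\ge1$, there is a symmetric $p$-pattern over $A$ in $s$ variables.
\end{lemma}

To control the radius we need the constants to be rare. Identify a permutation $x\in S_s$ with the word $(x(1),\ldots,x(s))$. Call a $p$-pattern $w$ over $\{1,\ldots,s\}$ in $s$ variables \emph{good} if $[w]$ is constant on $S_s$.

\begin{lemma}\label{lem:few}
For every $p$, $s$ and $\delta>0$, there is a good $p$-pattern in which the proportion of constants is less than $\delta$.
\end{lemma}

We first deduce the theorem. The passage from $x$ to its list of translates is as in~\cite{lrw,behague}.

\begin{proof}[Proof of Theorem~\ref{thm:transitive}]
Write $X=Gv\subset\R^n$ with $|v|=\rho(X)$ and $G=\{g_1,\ldots,g_s\}$. Take $w$, $\Omega$ and $P$ from Lemma~\ref{lem:few}. The number of $1$'s in $w(x)$ is the same for all $x\in S_s$, so each variable occurs the same number $t$ of times, and $ts>(1-\delta)|\Omega|$. Replace each constant $i$ of $w$ by the point $g_iv$, and for $x\in X$ put
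\[
\Phi(x)=\frac1{\sqrt{ts}}\,w(g_1x,\ldots,g_sx)\in(\R^n)^\Omega .
\]
Then $|\Phi(x)-\Phi(y)|^2=\frac1s\sum_i|g_ix-g_iy|^2=|x-y|^2$. Each list $(g_1x,\ldots,g_sx)$ is a rearrangement of $(g_1v,\ldots,g_sv)$, so $\Phi(X)$ lies in one orbit of $P$, acting by permuting the factors of $(\R^n)^\Omega$. The radius of this orbit is at most $\rho(X)/\sqrt{1-\delta}$. Now take $\delta$ small.
\end{proof}

The proof of Lemma~\ref{lem:symmetric} merges orbits one pair at a time using a cyclic shift. This is in the spirit of \kriz's argument~\cite{kriz}, with wreath products playing the role that they do in~\cite{behague,ilw}.

\begin{proof}[Proof of Lemma~\ref{lem:symmetric}]
We use induction on $s$, for all alphabets at once. For $s=1$ take $w=z_1$.

Let $s\ge2$. Consider the $p$-patterns $w$ for which $h=[w]$ is unchanged by permutations of $x_1,\ldots,x_{s-1}$; one example is $w=z_s$. Call a pair $(x,y)$ \emph{bad} if $y$ is a rearrangement of $x$ and $h(x)\ne h(y)$. Choose $w$, with its set $\Omega$ and group $P$, to have as few bad pairs as possible. Suppose for a contradiction that $(u,v)$ is bad.

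Let $B$ be the finite set of $P$-orbits on $A^\Omega$. Let $w_i$ be $w$ with $z_i$ and $z_s$ exchanged, and put $h_i=[w_i]$, so that $h_s=h$. The value $h(x)$ is a function of $x_s$ and the multiset of entries of $x$. The value $h_i(x)$ is the same function of $x_i$ and that multiset. Hence the multiset
\[
M(x)=\{h_1(x),\ldots,h_s(x)\}
\]
is unchanged when $x$ is rearranged. So $a=h(u)$ and $b=h(v)$ are distinct members of $M(u)=M(v)$. Let $c=(c_1,\ldots,c_{s-2})$ list its remaining members.

By induction there is a symmetric $p$-pattern $f$ over $B$ in $s-1$ variables, with group $Q$, say. Put $F=[f]$. Let $h'(x)$ be the orbit under cyclic shifts of the word
\begin{equation}\label{eq:necklace}
\Big(F\big(h_1(x),\ldots,h_{s-1}(x)\big),\ F\big(h_s(x),c\big),\ \underbrace{F(a,c),\ldots,F(a,c)}_{p-2}\Big).
\end{equation}
This function comes from a $p$-pattern $w'$ over $A$. Indeed, take $p$ copies of $f$. Substitute $(w_1,\ldots,w_{s-1})$ for the variables of the first copy, $(w_s,c)$ for those of the second, and $(a,c)$ for those of the others. Then replace each letter of $B$ by a word of $A^\Omega$ representing it. Give the resulting pattern $w'$ the group $(P\wr Q)\wr C_p$. By Lemma~\ref{lem:wreath}, $[w'](x)=[w'](y)$ if and only if $h'(x)=h'(y)$.

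As $F$ is symmetric, the word~\eqref{eq:necklace} is determined by $M(x)$ and $h(x)$. Therefore $h'$ is unchanged by permutations of $x_1,\ldots,x_{s-1}$, and every bad pair for $w'$ is bad for $w$. But at $u$ and at $v$ the word~\eqref{eq:necklace} is, respectively,
\[
\big(F(b,c),F(a,c),F(a,c),\ldots\big)\qquad\text{and}\qquad\big(F(a,c),F(b,c),F(a,c),\ldots\big),
\]
where all entries after the second equal $F(a,c)$. These are cyclic shifts of each other. So $w'$ has fewer bad pairs than $w$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:few}]
Good $p$-patterns exist by Lemma~\ref{lem:symmetric}. The same lemma gives a symmetric $p$-pattern $f$ over the alphabet $S_s$, with one variable $z_g$ for each $g\in S_s$. Let $Q$ be its group and $\theta<1$ its proportion of constants. It is enough to turn any good $p$-pattern $w$, with group $P$, into one whose proportion of constants is multiplied by $\theta$.

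Put $W=w(\mathrm{id})$. For $g\in S_s$ and a word $U$ over $\{1,\ldots,s\}$, let $g\circ U$ be the result of applying $g$ to every letter. This operation commutes with the action of $P$. Form $w'$, with group $P\wr Q$, by replacing the entries of $f$ with blocks as follows.
\begin{itemize}
\item Replace a variable $z_g$ by $W$ with each letter $i$ changed to the variable $z_{g(i)}$. This block has no constants, and at $x\in S_s$ it takes the value $(xg)\circ W$.
\item Replace a constant $g$ by $w$ with each constant $i$ changed to $g(i)$. At $x\in S_s$ this block takes the value $g\circ w(g^{-1}x)$, which is in the $P$-orbit of $g\circ W$.
\end{itemize}
The proportion of constants in $w'$ is $\theta$ times that in $w$. The $P$-orbits of the blocks of $w'(x)$ are obtained from the word $f\big((xg)_{g\in S_s}\big)$ by sending each letter $k$ to the $P$-orbit of $k\circ W$. Since $(xg)_g$ is a rearrangement of $(g)_g$, the $Q$-orbit of this word does not depend on $x$. So $w'$ is good by Lemma~\ref{lem:wreath}.
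\end{proof}

We end this section with the Block Sets Conjecture of~\cite{lrw}, in a strengthened form.

\begin{corollary}\label{cor:blocks}
For every finite alphabet $A$ and $u\in A^s$ there is a $d$ with the following property. For every $k$ there is an $n$ such that, whenever $A^n$ is $k$-coloured, some pattern $w$ of length $n$, containing each of $z_1,\ldots,z_s$ exactly $d$ times, has $\{w(x):x\text{ is a rearrangement of }u\}$ monochromatic.
\end{corollary}

\begin{proof}
We may assume $|A|\ge2$. Take a symmetric $2$-pattern $f$ over $A$ in $s$ variables, with group $P$ and with each variable occurring $t$ times. Kanellopoulos and Karamanlis~\cite{kk} proved that a finite soluble group $P$ has a number $d_0$ with the following property. For every $k$ there is an $N$ such that every $k$-colouring of $P^N$ admits $(g_1,\ldots,g_N)\in P^N$ and a set $I$ of $d_0$ indices for which replacing $g_i$ by $g_ig$ for all $i\in I$ gives the same colour for all $g\in P$.

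Apply this with $(g_1,\ldots,g_N)$ given the colour of the concatenation of $g_1f(u),\ldots,g_Nf(u)$. Let $w$ be the concatenation of the patterns $g_if$ for $i\in I$ and the words $g_if(u)$ for $i\notin I$, in order. For each rearrangement $x$ of $u$ we have $f(x)=gf(u)$ for some $g\in P$. So $w$ is as required, with $d=d_0t$.
\end{proof}

\section{Subtransitive sets lie in orbits of nearly the same radius}\label{sec:radius}

\begin{theorem}\label{thm:radius}
If $X$ is subtransitive and $\eps>0$, then $X$ has a copy in an orbit of radius less than $\rho(X)+\eps$.
\end{theorem}

In this section, a \emph{measure} is a finitely supported signed measure on $\R^n$. For a measure $\mu$ with negative part $\mu^-\ge0$, put
\[
q_\mu(y)=\int\ip{y}{\tau}^2\,d\mu(\tau),\qquad N(\mu)=\int|\tau|^2\,d\mu^-(\tau).
\]
Note that $N$ is subadditive. The next lemma lets us remove almost all the variance of an invariant measure in one direction, while creating only a small negative part. Gaussians are used for a related purpose in~\cite{openai}.

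\begin{lemma}\label{lem:deconvolve}
Let $G\le O(n)$ be finite, let $e$ be a unit vector and let $\delta>0$. There are a $G$-invariant probability measure $m$ with $q_m(y)=|y|^2$, and a measure $\nu$ of total mass $1$ supported on the line $\R e$, such that
\[
\int|h|^2\,d\nu(h)<-1+\delta\qquad\text{and}\qquad N(m*\nu)\le2n\delta .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:radius}]
We may assume that $X\subset Gv$, where $G\le O(n)$ is finite and contains $-I$. Let $\gamma$ be the point of the affine hull of $X$ nearest to the origin. Then $|x|^2=\rho(X)^2+|\gamma|^2$ for $x\in X$, so we may assume that $\gamma\ne0$. With $e=\gamma/|\gamma|$ we have $\ip xe=|\gamma|$ for all $x\in X$.

Call a measure \emph{balanced} if its image under $\tau\mapsto\ip x\tau$ is the same for all $x\in X$. The balanced measures form a vector space. This space contains the $G$-invariant measures and is closed under translation by multiples of $e$. So, with $m$ and $\nu$ from Lemma~\ref{lem:deconvolve}, the measure $\sigma=m*\nu$ is balanced. As $m$ has mean zero,
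\[
q_\sigma(y)=|y|^2-\kappa\ip ye^2,\qquad\text{where }\kappa=-\int|h|^2\,d\nu(h)>1-\delta .
\]

We now remove the negative part. The measure $\sigma'=\sum_{g\in G}g\sigma^-$ is $G$-invariant and satisfies $\sigma+\sigma'\ge0$. Moreover $q_{\sigma'}(y)\le\delta'|y|^2$, where $\delta'=2n|G|\delta$. The form $\delta'|y|^2-q_{\sigma'}(y)$ is $G$-invariant and positive semidefinite. Writing it as a sum of squares and averaging over $G$ shows that it equals $q_{\sigma''}$ for a $G$-invariant measure $\sigma''\ge0$. Thus $\mu=(\sigma+\sigma'+\sigma'')/(1+\delta')$ is non-negative and balanced, and
\[
q_\mu(y)=|y|^2-\frac{\kappa}{1+\delta'}\ip ye^2 .
\]

The non-negative balanced measures on the support of $\mu$ form a rational polyhedral cone. So $\mu=\sum_i\lambda_i\mu_i$, where $\lambda_i>0$ and each $\mu_i$ is balanced with non-negative integer weights. Let $\Phi(x)$ have a coordinate $\sqrt{\lambda_i}\ip x\tau$ for each $i$ and each atom $\tau$ of $\mu_i$, counted with multiplicity. The vectors $\Phi(x)$ for $x\in X$ are rearrangements of one another, so they lie in one orbit. For $x,y\in X$ we have $|\Phi(x)-\Phi(y)|^2=q_\mu(x-y)=|x-y|^2$, and
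\[
|\Phi(x)|^2=q_\mu(x)\le\rho(X)^2+\Big(1-\frac{1-\delta}{1+\delta'}\Big)|\gamma|^2 .
\]
The right-hand side tends to $\rho(X)^2$ as $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:deconvolve}]
Let $\phi$ be the standard Gaussian density on $\R$. Its translates span a dense subspace of $L^1(\R,(1+t^2)\,dt)$. Indeed, if $F(t)=O(1+t^2)$ integrates to zero against all of them, then the two-sided Laplace transform of $F\phi$ vanishes, so $F=0$ almost everywhere. By approximating a narrow probability density and normalising, we find a finitely supported $\nu$ on $\R$ such that $\psi=\phi*\nu$ satisfies
\[
\int\psi\,dt=1,\qquad\int t^2\psi\,dt<\delta,\qquad\int(1+t^2)\psi^-\,dt<\delta .
\]
Then $\nu$ has mass $1$, and $\int t^2\,d\nu=\int t^2\psi\,dt-1<-1+\delta$. Regard $\nu$ as a measure on $\R e$, with weights $\nu_h$. If $f$ is the standard Gaussian density on $\R^n$, then
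\[
\int|\tau|^2(f*\nu)^-(\tau)\,d\tau=\int(t^2+n-1)\psi^-\,dt\le n\delta .
\]

It remains to replace $f$ by a finitely supported measure. For a finite set $S$, let $f_S$ be the measure with weight $f(\tau)$ at each $\tau\in S$. The weight of $f_S*\nu$ at $\tau$ is
\[
1_S(\tau)(f*\nu)(\tau)+\sum_h\nu_hf(\tau-h)\big(1_{S+h}(\tau)-1_S(\tau)\big).
\]
Hence $N(f_S*\nu)\le B(S)$, where
\[
B(S)=\sum_{\tau\in S}|\tau|^2(f*\nu)^-(\tau)+\sum_h|\nu_h|\sum_{\tau\in S\triangle(S+h)}|\tau|^2f(\tau-h).
\]
Fix $\eta>0$. The vectors $gh$, for $g\in G$ and $h$ in the support of $\nu$, generate a free abelian group of finite rank. A large box $Z$ in this group satisfies $|gZ\triangle(gZ+h)|\le\eta|Z|$ for all such $g$ and $h$. For $\theta\in\R^n$ put
\[
m_\theta=\frac1{|G||Z|}\sum_{g\in G}f_{g(\theta+Z)},\qquad B_\theta=\frac1{|G||Z|}\sum_{g\in G}B\big(g(\theta+Z)\big).
\]
Then $m_\theta$ is $G$-invariant and $N(m_\theta*\nu)\le B_\theta$. Integrating over $\theta$ gives $\int m_\theta(\R^n)\,d\theta=1$ and $\int q_{m_\theta}(y)\,d\theta=|y|^2$. For small enough $\eta$ it also gives
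\[
\int B_\theta\,d\theta\le n\delta+\eta\sum_h|\nu_h|\int|\tau|^2f(\tau-h)\,d\tau\le2n\delta .
\]
The integral of an integrable function with values in a finite-dimensional space lies in the convex cone generated by those values. Apply this to $\theta\mapsto(m_\theta(\R^n),q_{m_\theta},B_\theta)$. The corresponding finite non-negative combination of the $m_\theta$ is the required $m$.
\end{proof}

\section{Sets with constant tensor are subtransitive}\label{sec:tensor}

In this section we complete the proof of Theorem~\ref{thm:main}. By a \emph{lattice} we mean a finitely generated subgroup of $\Q^n$ that spans $\Q^n$.

\begin{lemma}\label{lem:balance}
Let $\cS$ be a non-empty finite set of rational orthogonal $n\times n$ matrices, let $L$ be a lattice and let $\tau\in L$. There is a finite list of pairs $(c_j,\tau_j)\in\Q^n\times L$, with $\tau_1=\tau$, such that the multiset $\{c_j+s\tau_j\}_j$ is the same for all $s\in\cS$.
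\end{lemma}

Before proving the lemma we give its applications.

\begin{proof}[Proof that (ii) and (iv) are equivalent in Theorem~\ref{thm:main}]
If $X\subset Gv$, then $x\mapsto|G|^{-1/2}(gx)_{g\in G}$ is an isometric embedding whose values are rearrangements of one another. This gives (iv).

Conversely, suppose that the tensor is constant on $X\subset\R^n$. Choose reals $\theta_1,\ldots,\theta_r$, linearly independent over $\Q$, such that each $x\in X$ can be written as $\sum_k\theta_kx^{(k)}$ with $x^{(k)}\in\Q^n$. Then
\[
\sum_ix_i\otimes x_i=\sum_{k,l}\ip{x^{(k)}}{x^{(l)}}\,\theta_k\otimes\theta_l ,
\]
so the Gram matrix of $x^{(1)},\ldots,x^{(r)}$ does not depend on $x$. Fix $v\in X$. By Witt's extension theorem, for each $x\in X$ there is a rational orthogonal $s_x$ with $s_xx^{(k)}=v^{(k)}$ for all $k$. Thus $x=s_x^{\mathsf T}v$.

Let $H$ be the group of signed permutation matrices. Apply Lemma~\ref{lem:balance} to $\cS=\{s_xh:x\in X,\ h\in H\}$, $L=\mathbb Z^n$ and any $\tau\ne0$. The vectors
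\[
\Phi(x)=\big(\ip v{c_j+s_xh\tau_j}\big)_{j,h}=\big(\ip v{c_j}+\ip x{h\tau_j}\big)_{j,h}
\]
are rearrangements of one another. Also $|\Phi(x)-\Phi(y)|^2=\frac{|H|}n\big(\sum_j|\tau_j|^2\big)|x-y|^2$. So a rescaling of $\Phi$ embeds $X$ in an orbit.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rational}]
The circumcentre is a rational affine combination of the points, so their Gram matrix about the circumcentre is rational. By diagonalising over $\Q$ and using the four-square theorem, we can realise this Gram matrix in some $\Q^n$. The tensor in (iv) is then $\rho(X)^2(1\otimes1)$ at every point.
\end{proof}

Lemma~\ref{lem:balance} asks for a positive element in a module over a Laurent polynomial ring. Such problems were studied by Handelman~\cite{handelman} and by Einsiedler, Mouat and Tuncel~\cite{emt}. We borrow from them the strategy of looking first at each direction at infinity and then at each positive point, but we do not use their results. The same rings are used in~\cite{openai} to produce signed identities.

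We need the Artin--Rees lemma: if $\mathfrak a$ is an ideal of a Noetherian ring and $H'\subseteq H$ are finitely generated modules, then there is a $C$ with $\mathfrak a^NH\cap H'\subseteq\mathfrak a^{N-C}H'$ for all $N\ge C$.

\begin{proof}[Proof of Lemma~\ref{lem:balance}]
We use induction on $|\cS|$, the case $|\cS|=1$ being trivial. Fix $s_0\in\cS$. Let $V=\sum_{s\in\cS}(s-s_0)L$, a discrete subgroup of $\R^n$, and let $E$ be its real span. Let $R=\R[V]$ be the group algebra, with basis $\{z^v:v\in V\}$. For $c\in V$ and $\tau\in L$, call
\[
[c,\tau]=\big(z^{c+(s-s_0)\tau}\big)_{s\in\cS}\in R^\cS
\]
a \emph{term}. Products of terms are terms. Their real span $\cA$ is a subalgebra of $R^\cS$ containing the diagonal, which we identify with $R$. Let $M=\cA/R$, a finitely generated $R$-module. Let $K\subseteq M$ be the convex cone generated by the terms, and write $a\le b$ if $b-a\in K$. This relation is preserved by multiplication by each $z^v$.

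It suffices to prove that $K=M$. For then $[0,\tau]+\sum_j\lambda_j[c_j,\tau_j]$ is diagonal for some terms $[c_j,\tau_j]$ and some $\lambda_j\ge0$. This is a rational linear condition, so we may take the $\lambda_j$ rational, and clearing denominators gives the required list.

The induction hypothesis has the following consequence.
\begin{itemize}
\item[$(*)$] If $\emptyset\ne T\subsetneq\cS$ and $u=[c,\tau]$ is a term, then there is a sum of terms $a$ such that the entries of $u+a$ indexed by $T$ are all equal.
\end{itemize}
To see this, take the list for $T$ and $\tau$, and translate the $c_j$ so that $c_1+s_0\tau_1=c$. Since $c_j+s\tau_j\equiv c_j+s_0\tau_j$ modulo $V$, we may discard all $j$ with $c_j+s_0\tau_j\notin V$. The remaining pairs with $j\neq1$ give the terms $[c_j+s_0\tau_j,\tau_j]$ of $a$.

For $\varphi\in E$, the \emph{$\varphi$-classes} are the fibres of the map $s\mapsto s^{\mathsf T}\varphi$ on $\cS$. If $\varphi\ne0$ there are at least two, since otherwise $\varphi$ would be orthogonal to $E$.

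\begin{claim}\label{cl:damp}
For each $\varphi$-class $T$ there is a term $d_T$ whose entries are $1$ on $T$, and are of the form $z^v$ with $\ip\varphi v<0$ outside $T$.
\end{claim}
\begin{proof}[Proof of Claim]
Fix $t\in T$. The subspace $\{\tau\in\R^n:s\tau=t\tau\text{ for all }s\in T\}$ is defined over $\Q$ and contains $\tau^*=t^{\mathsf T}\varphi$. For $s\notin T$, the vectors $s^{\mathsf T}\varphi$ and $t^{\mathsf T}\varphi$ are distinct and have length $|\varphi|$, so
\[
\ip\varphi{(s-t)\tau^*}=\ip{s^{\mathsf T}\varphi}{t^{\mathsf T}\varphi}-|\varphi|^2<0 .
\]
Some $\tau\in L$ in the subspace satisfies the same strict inequalities. Take $d_T=[(s_0-t)\tau,\tau]$.
\end{proof}

Choose terms $u_1,\ldots,u_r$ that generate $M$ over $R$, and put $U=\sum_iu_i$.

\begin{claim}\label{cl:push}
For each non-zero $\varphi\in E$ there is an $f\in R$ with non-negative coefficients, supported on $\{v:\ip\varphi v<0\}$, such that $U\le fU$.
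\end{claim}
\begin{proof}[Proof of Claim]
Let $u$ be one of the $u_i$. For each $\varphi$-class $T$, take $a_T$ from $(*)$ and let $b_T\in R$ be the common entry of $u+a_T$ on $T$. Put $b=\sum_Tb_T$ and
\[
y_N=u-b+\sum_Td_T^N(a_T+b-b_T)\in\cA .
\]
Each $a_T+b-b_T$ is a sum of terms, so $u\le y_N$ in $M$. For $s\in T$, the $s$-entry of $y_N$ is
\[
\sum_{T'\ne T}(d_{T'})_s^N\,(a_{T'}+b-b_{T'})_s .
\]
Let $R_0$ be the subalgebra of $R$ generated by the monomials $(d_{T'})_s$ with $s\notin T'$, and let $\mathfrak a$ be the ideal of $R_0$ that they generate. The formula shows that $y_N\in\mathfrak a^NH$, for a finitely generated $R_0$-submodule $H\subseteq R^\cS$ which does not depend on $N$. By Artin--Rees, $y_N\in\mathfrak a^{N-C}(\cA\cap H)$.

Now $\cA\cap H$ has finitely many generators over $R_0$, and in $M$ each is a fixed $R$-linear combination of the $u_j$. The values of $\ip\varphi v$ on the supports of elements of $\mathfrak a^{N-C}$ tend uniformly to $-\infty$. So for large $N$ we have $y_N=\sum_jf_ju_j$ in $M$, with every $f_j$ supported on $\{v:\ip\varphi v<0\}$. Replace the coefficients of the $f_j$ by their absolute values, and sum over $j$ and over the choices of $u$.
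\end{proof}

\begin{claim}\label{cl:unit}
There is a $U_0\in K$ such that each $a\in M$ satisfies $-CU_0\le a\le CU_0$ for some $C>0$.
\end{claim}
\begin{proof}[Proof of Claim]
By compactness, there are $\delta>0$ and finitely many elements $f$ as in Claim~\ref{cl:push} such that, for every unit vector $\varphi\in E$, one of them is supported on $\{v:\ip\varphi v\le-\delta\}$. Let $v\in V$ be longer than a sufficiently large constant $r_0$, and take the $f$ for $\varphi=v/|v|$. Then $z^vU\le z^vfU$, and $z^vf$ is supported on vectors strictly shorter than $v$. As $V$ is discrete, induction on $|v|$ shows that every $z^vU$ is at most a multiple of $U_0=\sum_{|v|\le r_0}z^vU$. The claim follows, since the $z^vu_i$ span $M$ and $0\le z^vu_i\le z^vU$.
\end{proof}

Suppose now that $K\ne M$. Then $-U_0\notin K$, by Claim~\ref{cl:unit}. The Hahn--Banach theorem, applied to the sublinear function $a\mapsto\inf\{\lambda:a\le\lambda U_0\}$, gives a linear functional $\Psi$ on $M$ with $\Psi\ge0$ on $K$ and $\Psi(U_0)=1$. By Claim~\ref{cl:unit}, the set of all such functionals is convex and compact in the pointwise topology, and a non-zero functional that is non-negative on $K$ is positive at $U_0$. So each $v\in V$ gives a continuous self-map $\Psi\mapsto\Psi(z^v\,\cdot\,)/\Psi(z^vU_0)$ of this set. It has a fixed point by the Schauder--Tychonoff theorem. The fixed points with a given value of $\Psi(z^vU_0)$ form a compact convex set that is preserved by the other maps. Running through a basis of $V$, we obtain $\Psi$ and $\zeta\in E$ with
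\begin{equation}\label{eq:eigen}
\Psi(z^va)=e^{\ip\zeta v}\Psi(a)\qquad\text{for all }v\in V,\ a\in M .
\end{equation}

Let $\mathfrak m$ be the kernel of the homomorphism $R\to\R$ with $z^v\mapsto e^{\ip\zeta v}$, so that $\Psi$ vanishes on $\mathfrak mM$. By Artin--Rees, $\mathfrak m^k(R^\cS/R)\cap M\subseteq\mathfrak mM$ for some $k$. Hence $\Psi$ extends to a functional on $R^\cS/R$ vanishing on $\mathfrak m^k(R^\cS/R)$. A functional on $R$ vanishing on $\mathfrak m^k$ has the form $z^v\mapsto e^{\ip\zeta v}q(v)$, where $q$ is killed by all $k$-fold differences and so is a polynomial. Thus there are polynomials $q_s$ on $E$ with
\[
\Psi\big((z^{v_s})_{s\in\cS}\big)=\sum_{s\in\cS}e^{\ip\zeta{v_s}}q_s(v_s)\qquad\text{and}\qquad\sum_{s\in\cS}q_s=0 .
\]
Extend each $q_s$ to $\R^n$ by composing with the orthogonal projection onto $E$.

Let $T$ be a $\zeta$-class, let $t\in T$, and take $d_T$ from Claim~\ref{cl:damp} with $\varphi=\zeta$. Exponential decay beats polynomial growth, so
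\[
\lim_{N\to\infty}\Psi\big([c,\tau]\,d_T^N\big)=e^{\ip\zeta{c+(t-s_0)\tau}}P_T(c,\tau),\quad\text{where }P_T(c,\tau)=\sum_{s\in T}q_s\big(c+(s-s_0)\tau\big).
\]
Therefore $P_T\ge0$ on $V\times L$, and by~\eqref{eq:eigen} it does not depend on $c\in V$. Being a polynomial, it then does not depend on $c\in\R^n$ for any $\tau\in\R^n$, and we write it as $P_T(\tau)$. Taking $c=s_0\tau$, and then taking $\tau=0$, gives
\[
P_T(\tau)=\sum_{s\in T}q_s(s\tau)\qquad\text{and}\qquad\sum_{s\in T}q_s(c)=P_T(0)\ \text{ for all }c\in\R^n .
\]
Let $\xi$ be a standard Gaussian vector in $\R^n$. Each $s$ is orthogonal, so $\mathbb E\,P_T(\lambda\xi)=\mathbb E\sum_{s\in T}q_s(\lambda\xi)=P_T(0)$ for all $\lambda>0$. If $P_T$ were not constant, its leading form would be non-negative on $L$, and hence on $\R^n$, and this expectation would tend to infinity with $\lambda$. So each $P_T$ is a non-negative constant. These constants sum to $\sum_sq_s=0$, so they all vanish. Then $\Psi$ vanishes on every term, contradicting $\Psi(U_0)=1$.
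\end{proof}

\section{Extra radius and unbounded derived length are necessary}\label{sec:sharp}

Let $X_m$ be the set of permutations of $(\alpha_1,\ldots,\alpha_m)$, where the $\alpha_i$ are distinct reals. Part (b) of Theorem~\ref{thm:sharp} rests on the following lemma.

\begin{lemma}\label{lem:modulus}
Suppose that $2k\le m-2$. A complex polynomial of degree at most $k$ that has constant modulus on $X_m$ is constant on $X_m$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
(a) Take algebraically independent reals $\alpha,\beta$ close to $1$, and unit vectors $x_1,x_2,x_3\in\R^2$ with $x_3=\alpha x_1+\beta x_2$. These form a triangle, which is subtransitive~\cite{lrw} and has circumradius $1$. A copy $g_1v,g_2v,g_3v$ in an orbit $Gv$ of radius $1$ has its circumcentre at the origin, so $(g_3-\alpha g_1-\beta g_2)v=0$. Then $g_3-\alpha g_1-\beta g_2$ is also singular in the regular representation of $G$. But its determinant there is an integer polynomial in $\alpha$ and $\beta$ with constant term $\pm1$, a contradiction.

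(b) An isometric embedding of $X_m$ is the restriction of an affine map. So it is enough to prove the following by induction on $\ell\ge0$. Let a finite soluble group $G$ of derived length at most $\ell$ act unitarily on a finite-dimensional complex space $W$. If $F\colon X_m\to W$ is a polynomial map of degree at most $k$ with values in one orbit, and $2^\ell k\le m-2$, then $F$ is constant.

This is clear for $\ell=0$. For $\ell\ge1$, let $A$ be an abelian normal subgroup such that $G/A$ has derived length at most $\ell-1$, and put
\[
F'(x)=\frac1{|A|}\sum_{a\in A}\big(aF(x)\big)\big(aF(x)\big)^* .
\]
The group $G/A$ acts by conjugation on the endomorphisms of $W$ that commute with $A$. The map $F'$ has degree at most $2k$ and takes values in one orbit of this action, so it is constant by induction. In an orthonormal basis of eigenvectors for $A$, the diagonal entries of $F'(x)$ are the squared moduli of the coordinates of $F(x)$. By Lemma~\ref{lem:modulus}, each of these coordinates is constant.
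\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:modulus}]
Let $\pi_j=\sum_ix_i^j$, and let $J\subset\C[x_1,\ldots,x_m]$ be the ideal generated by the leading forms of the polynomials that vanish on $X_m$. It has codimension $|X_m|=m!$ as a vector subspace. It contains $\pi_1,\ldots,\pi_m$, which form a regular sequence and generate an ideal of codimension $m!$. Hence $J=(\pi_1,\ldots,\pi_m)$.

Next, the ideal $J_0=(\pi_1,\ldots,\pi_{2k})$ is prime. Indeed, where the Jacobian of these polynomials has rank less than $2k$, there are fewer than $2k$ distinct coordinates. The only such common zero is the origin, by the Vandermonde determinant. So the quotient by $J_0$ is a complete intersection of dimension $m-2k\ge2$ that is regular away from the origin. It is normal by Serre's criterion, and being a connected graded ring it is a domain.

Suppose that $P$ has degree at most $k$, has constant modulus on $X_m$, and is not constant there. Choose $P$ to have least degree among polynomials with the same values on $X_m$, so that its leading form $P_0$ is not in $J$. Then neither $P_0$ nor its conjugate $\overline{P_0}$ is in $J_0$. But $P\overline P$ is constant on $X_m$, so $P_0\overline{P_0}\in J$. This form has degree at most $2k$, so it lies in $J_0$, a contradiction.
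\end{proof}

\section{Open questions}\label{sec:open}

The groups built in Section~\ref{sec:transitive} are enormous, while Theorem~\ref{thm:sharp} gives only a logarithmic lower bound on their derived length.

\begin{question}
What is the least $\ell=\ell(m)$ such that the permutations of any vector in $\R^m$ embed in an orbit of a soluble group of derived length $\ell$?
\end{question}

The triangle in Theorem~\ref{thm:sharp}(a) is not transitive, which leaves the following possibility.

\begin{question}
Does every transitive set $X$ embed in a soluble set of circumradius exactly $\rho(X)$?
\end{question}

Finally, Corollary~\ref{cor:ncs} does not cover the Ramsey sets that fail to be subtransitive, such as the kites of~\cite{kites}. It is noted in~\cite{ncs} that the following may have a positive answer.

\begin{question}
Is every Ramsey set nearcircumsphere-Ramsey?
\end{question}

\end{document}
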